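\documentclass{article}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defin}[thm]{Definition}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{R\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Coker}{\operatorname{Coker}}
\newcommand{\Cone}{\operatorname{Cone}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\bA}{{\mathbb A}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bG}{{\mathbb G}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bZ}{{\mathbb Z}}

\begin{document}
\title{On autoequivalences of cotangent bundles\\ of projective spaces}
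\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
 For every $n\geq 2$, we classify the $\bP^{n}$-objects on the cotangent
 bundle of $\bP^{n}$ and determine its group of Fourier-Mukai
 autoequivalences. We do the same for spherical objects on the local
 model of the standard flop, and our classification also covers the
 canonical bundle of $\bP^{n}$.
\end{abstract}

\section{Introduction}

Spherical objects were introduced in \cite{ST}, and $\bP^{n}$-objects in
\cite{HT}. Each such object gives an autoequivalence of a derived
category, called its twist. On a local Calabi-Yau variety, some of these
objects are visible as sheaves on the exceptional locus. The problem is
to decide whether their twists produce all the others and, together with
the evident functors, all autoequivalences.

Results of this kind have been obtained for surfaces and $2$-Calabi-Yau
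categories in \cite{IU}, \cite{IUU}, \cite{BB}, and \cite{BDL}, and for
threefold flops in \cite{HW}, \cite{KS}, and \cite{Sh}. For the
canonical bundle of $\bP^{2}$, the autoequivalences preserving one
component of the stability manifold were found in \cite{BM}. For Mukai
flops and standard flops of higher dimension, equivalences and relations
among them were constructed in \cite{BO}, \cite{Ka}, \cite{Na},
\cite{HLS}, \cite{ADM}, and \cite{Ha}. As far as we know, neither the
objects nor the groups have been determined for these flops in any
dimension above three.

Our main result solves this problem for $Y=T^{*}\bP^{n}$ with $n\geq 2$.
Up to a shift, every $\bP^{n}$-object on $Y$ is obtained from a line
bundle on the zero section by twists in such line bundles (Theorem
\ref{thm:P}). The group of Fourier-Mukai autoequivalences contains
$F_{2}\times \Aut(Y)\times \bZ$ with index two, where $F_{2}$ is free of
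rank two, and the other coset comes from the Mukai flop (Theorem
\ref{thm:aut}). The case $n=1$ is treated in \cite{IU}. Both theorems
rest on a classification of spherical objects on the total space of
$\cO(-1)^{\oplus (n+1)}$ (Theorem \ref{thm:spherical}). Its proof allows
a weighted projective space as the base, and so applies to the canonical
bundle of $\bP^{n}$ as well (Corollary \ref{cor:canonical}).

We first show that spherical objects are equivariant for $\SL_{n+1}$,
and then lower their highest weights by twists. Reduction by twists goes
back to \cite{IU}. On a surface it uses a spectral sequence with three
columns, whose middle column survives; see \cite{IU} and \cite[Lemma
3.1]{Ok}. We get three columns in every dimension by resolving in only
two of the fiber coordinates. Equivariance of rigid objects was used in
\cite{Po} and \cite{Se}, and the device of composing a map onto one
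extreme factor with a map from the other appears in \cite{BDL} and
\cite{HW}.

\subsection{Definitions}
We work over $\bC$ and fix $n\geq 2$. The bounded derived category of
coherent sheaves on $Y$ is $D(Y)$, and $D_{Z}(Y)$ is the subcategory of
objects supported on $Z$. Functors are derived. We put
$\Hom^{*}=\oplus_{i}\Hom^{i}$, and write $V^{\vee}$ for the dual of $V$.

\subsubsection{Autoequivalences}
For a smooth quasi-projective variety $Y$, let $\Aut D(Y)$ be the group
of isomorphism classes of autoequivalences which, along with their
inverses, have Fourier-Mukai kernels in $D(Y\times Y)$ with support
proper over both factors.

\subsubsection{Spherical objects and $\bP^{n}$-objects}
Let $Y$ be smooth of dimension $d$ with trivial canonical bundle. An
object $S\in D(Y)$ is {\it spherical} if $\Hom^{*}(S,S)\cong \bC\oplus
\bC[-d]$. Its twist and the inverse fit into exact triangles
\begin{align*}
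 \Hom^{*}(S,E)\otimes S\to E\to T_{S}(E), \qquad
 T_{S}^{-1}(E)\to E\to \Hom^{*}(E,S)^{\vee}\otimes S,
\end{align*}
and $T_{S}(S)\cong S[1-d]$ (\cite{ST}). If $d=2n$, then $S$ is a {\it
$\bP^{n}$-object} when $\Hom^{*}(S,S)\cong \bC[u]/(u^{n+1})$ with $\deg
u=2$. Its twist is defined in \cite{HT}.

\subsubsection{The spaces $X$ and $X'$}
Let $Z$ be the weighted projective stack $\bP(c_{0},\ldots,c_{m})$,
where $m\geq 0$ and the positive integers $c_{i}$ add up to $n+1$. In
Section \ref{sec:cot}, only $Z=\bP^{n}$ is needed. The canonical bundle
of $Z$ is $\cO(-n-1)$, every line bundle is some $\cO(k)$, and
$\cO,\ldots,\cO(n)$ is a full exceptional collection (\cite{AKO}). For
$m=0$, these bundles are the characters of $\mu_{n+1}$.

Let $X$ be the total space of $\cO(-1)^{\oplus(n+1)}$ over $Z$, with
fiber coordinates $y_{0},\ldots,y_{n}\in H^{0}(X,\cO(-1))$. It has
dimension $d=m+n+1\geq 3$. The group $G=\SL_{n+1}$ acts on the $y_{i}$,
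and the canonical bundle of $X$ is equivariantly trivial. The map $X\to
\Spec H^{0}(X,\cO)$ is proper. One of its fibers is the zero section
$Z$, and the others are points.

Let $X'\subset X$ be given by $y_{0}=y_{1}=0$, and let $\pi:X\to X'$ be
the projection. The dimension of $X'$ is $d-2$, and its canonical bundle
is $\cO(-2)$. We write $S_{k}$ for $\cO_{Z}(k)$, on $X$ as well as on
$X'$. The index $k$ runs over $\Pic Z$, which is $\bZ$ for $m>0$ and
$\bZ/(n+1)$ for $m=0$.

\begin{lem}\label{lem:lines}
 (a) $\Hom^{i}_{X}(S_{k},S_{l})\cong\bigoplus_{j=0}^{n+1}
 H^{i-j}(Z,\cO(l-k-j))^{\oplus\binom{n+1}{j}}$; in particular, $S_{k}$
 is spherical on $X$. (b) $\Hom^{*}_{X'}(S_{k},S_{k})=\bC$ and
 $\Hom^{*}_{X'}(S_{k},S_{k}(-2))\cong\bC[2-d]$. (c)
 $\Hom^{*}_{X'}(S_{k},S_{l}(-1))=0$ if and only if $k=l$.
\end{lem}
\begin{proof}
 The differentials of the Koszul resolution of $\cO_{Z}$ vanish on $Z$.
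 This gives (a), and the same formula on $X'$ with $n-1$ in place of
 $n+1$. Part (b) follows. The space in (c) vanishes exactly when
 $\cO(c)$ is acyclic for the $n$ integers $l-k-n\leq c\leq l-k-1$. For
 $m=0$, this means that $n+1$ divides $l-k$. For $m>0$, the bundles
 $\cO(ic_{0})$ and $\cO(-n-1-ic_{0})$ with $i\geq 0$ are not acyclic.
 Since $c_{0}\leq n$, the only run of $n$ acyclic bundles is
 $\cO(-n),\ldots,\cO(-1)$.
\end{proof}

We put $T_{k}=T_{S_{k}}$, an autoequivalence of $D(X)$.

\subsubsection{Small objects}
\begin{defin}
 An object $E\in D(X)$ is {\it small} if $\Hom^{i}(E,E)=0$ for $i<0$,
 $\Hom(E,E)=\bC$, and $\dim\Hom^{i}(E,E)<n$ for $i>0$.
\end{defin}

Spherical objects are small, and autoequivalences preserve smallness.

\begin{lem}\label{lem:simple}
 Let $E$ be an object on $X$, or on a closed substack of $X$, with
 $\Hom(E,E)=\bC$ and $\Hom^{i}(E,E)=0$ for $i<0$. (a) The support of $E$
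 lies in $Z$ or is a point. (b) If a nonzero sheaf $F$ is a quotient of
 the highest cohomology sheaf of $E$ and a subsheaf of the lowest one,
 then $E$ is a shift of $F$.
\end{lem}
\begin{proof}
 Global functions act on $E$ by scalars, which gives (a). For (b), let
 $\cH^{a}(E)$ and $\cH^{b}(E)$ be the lowest and the highest cohomology
 sheaves. The composite $E\to F[-b]\to E[a-b]$ is nonzero on cohomology.
 So $a=b$, and the composite is invertible.
\end{proof}

\section{Equivariant objects and spectral sequences}
\subsection{Equivariant objects}

\begin{prop}\label{prop:equiv}
 A small object $E$ is supported on $Z$, and it lifts to the
 $G$-equivariant derived category, uniquely up to isomorphism. The group
 $G$ acts trivially on $\Hom^{*}(E,E)$.
\end{prop}
\begin{proof}
 Let $a,p:G\times X\to X$ be the action and the projection. By Lemma
 \ref{lem:simple} (a), the supports of $p^{*}E$ and $a^{*}E$ are proper
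 over $G$. So the direct image $\cH$ of $(p^{*}E)^{\vee}\otimes a^{*}E$
 on $G$ is a perfect complex, with fiber $\RHom(E,g^{*}E)$ at $g$.

 Near $1\in G$, the complex $\cH$ is represented by free modules of
 ranks $e_{i}=\dim\Hom^{i}(E,E)$. It starts with a map $\cO\to
 \cO^{\oplus e_{1}}$ that vanishes at $1$. Let $B\ni 1$ be an affine
 open part of an irreducible component of the zero locus of this map.
 Its codimension is less than $n$. The generator of $\cO$ gives a
 morphism $p^{*}E\to a^{*}E$ on $B\times X$, which is invertible over
 $1$, and hence over a neighborhood of $1$. After shrinking $B$, we have
 $g^{*}E\cong E$ for all $g$ in the subgroup $K$ generated by $B$. This
 subgroup is closed (\cite[Proposition 2.2]{Bo}), and $\dim G/K<n$. If
 $K$ were proper, a maximal torus would act on $G/K$ with finite kernel,
 and so with an orbit of dimension $n$. Hence $K=G$.

 The fibers of $\cH$ now have cohomology of constant dimension. So its
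 lowest cohomology sheaf $\cH^{0}$ is a line bundle, compatible with
 base change. Since $\Pic G=0$, we get an isomorphism $p^{*}E\to a^{*}E$
 that is the identity over $1$. The two sides of the cocycle condition
 differ by a unit on $G\times G$, which is constant and thus equal to
 one. Objects without negative self-extensions satisfy descent
 (\cite[3.2.4]{BBD}; see also \cite{El}), so $E$ has an equivariant
 lift.

 Any representation of $G$ of dimension at most $n$ is trivial. This
 gives the last claim. Applied to the line of morphisms between two
 lifts, it also gives the uniqueness. Finally, $G$ fixes no point
 outside $Z$, so $E$ is supported on $Z$ by Lemma \ref{lem:simple} (a).
\end{proof}

We always give a small object this equivariant structure. Since $S_{k}$
is equivariant, $T_{k}$ acts on equivariant objects, and the triangles
for $T_{k}^{\pm 1}$ are equivariant.

Let $\SL_{2}\subset G$ be the subgroup acting on $y_{0}$ and $y_{1}$,
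and let $\bG_{m}\subset \SL_{2}$ be the torus for which $y_{0}$ has
weight $1$ and $y_{1}$ has weight $-1$. A subscript $t$ will denote the
part of weight $t$. Since $\SL_{2}$ acts trivially on $X'$, an
equivariant object $E\in D_{Z}(X)$ gives a finite decomposition and
commuting morphisms
\begin{align*}
 \pi_{*}E=\oplus_{r}E_{r},\qquad
 y_{0}:E_{r}\to E_{r+1}(-1),\qquad y_{1}:E_{r}\to E_{r-1}(-1)
\end{align*}
in $D_{Z}(X')$. The sheaf $S_{k}$ has weight zero. The Weyl element of
$\SL_{2}$ gives isomorphisms $E_{r}\cong E_{-r}$ that exchange $y_{0}$
and $y_{1}$ up to sign. We refer to these as the {\it symmetry} of $E$.

\begin{defin}
 For $E\neq 0$, the {\it highest weight} $w(E)\geq 0$ is the largest $r$
 with $E_{r}\neq 0$.
\end{defin}

\subsection{Spectral sequences}
Morphisms to or from the objects $E_{r}$ are taken in $D(X')$.

\begin{prop}\label{prop:spec}
 For equivariant $E,F\in D_{Z}(X)$ and $t\in \bZ$, there is a spectral
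 sequence converging to $\Hom^{p+q}_{X}(E,F)_{t}$ whose only columns are
 \begin{align*}
  \mathsf{E}_{1}^{0,q}&=\oplus_{r}\Hom^{q}(E_{r},F_{r+t}),\\
  \mathsf{E}_{1}^{1,q}&=\oplus_{r}\Hom^{q}(E_{r},F_{r+t+1}(-1)\oplus
  F_{r+t-1}(-1)),\\
  \mathsf{E}_{1}^{2,q}&=\oplus_{r}\Hom^{q}(E_{r},F_{r+t}(-2)).
 \end{align*}
 Up to signs, $d_{1}(f)=([y_{0},f],[y_{1},f])$ and
 $d_{1}(g_{0},g_{1})=[y_{1},g_{0}]-[y_{0},g_{1}]$. The edge map to the
 zeroth column is $\pi_{*}$. The only higher differential is
 $d_{2}:\mathsf{E}_{2}^{0,q}\to \mathsf{E}_{2}^{2,q-1}$; in particular,
 $\mathsf{E}_{2}^{1,q}=\mathsf{E}_{\infty}^{1,q}$.
\end{prop}
\begin{proof}
 The Koszul complex of the diagonal in $X\times_{X'}X$ gives an
 equivariant resolution
 \begin{align*}
  0\to \pi^{*}\pi_{*}E(2)\to \pi^{*}\pi_{*}E(1)^{\oplus 2}\to
  \pi^{*}\pi_{*}E\to E\to 0,
 \end{align*}
 whose differentials have the entries $y_{i}\otimes 1-1\otimes y_{i}$
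 for $i=0,1$. Apply $\RHom(-,F)$, use the adjunction, and take the part
 of weight $t$.
\end{proof}

\begin{cor}\label{cor:top}
 Let $w=w(E)$ and $w'=w(F)$. The weights of $\Hom_{X}^{*}(E,F)$ are at
 most $w+w'+1$, and its part of that weight is
 $\Hom^{*}(E_{-w},F_{w'}(-1))[-1]$.
\end{cor}

\section{Spherical objects}
\subsection{Highest weights}

\begin{lem}\label{lem:base}
 If $0\neq B\in D(Z)$ satisfies $\Hom^{*}(B,B(-j))=0$ for $1\leq j\leq
 n$, then $B\cong V\otimes\cO(k)$ for some $k$ and some graded vector
 space $V$.
\end{lem}
\begin{proof}
 The object $B^{\vee}\otimes B$ is right orthogonal to
 $\cO(1),\ldots,\cO(n)$, so it is a sum of shifts of $\cO$. Hence, for
 each point $x$, restriction to the derived fiber is an isomorphism of
 graded algebras $\Hom^{*}(B,B)\to \End^{*}(H^{*}(B|_{x}))$. The matrix
 units at one point give $B\cong V\otimes B_{0}$ with
 $\Hom^{*}(B_{0},B_{0})=\bC$. The same isomorphisms for $B_{0}$ show that
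 all its derived fibers have dimension one. So $B_{0}$ is a shifted line
 bundle.
\end{proof}

\begin{lem}\label{lem:key}
 If $0\neq A\in D_{Z}(X')$ satisfies $\Hom^{*}(A,A(-1))=0$, then $A\cong
 V\otimes S_{k}$ for some $k$ and some graded vector space $V$.
\end{lem}
\begin{proof}
 Let $\iota:Z\to X'$ be the zero section and $\rho:X'\to Z$ the
 projection. Put $B=\rho_{*}A$, and let $\tau$ be the functor $(1)[1]$.
 For an object $C$, write $(1+\tau)C$ for $C\oplus \tau C$.

 The morphisms $y_{2},\ldots,y_{n}:A\to A(-1)$ are zero by assumption.
 Taking their cones one after another, we get
 $\iota_{*}\iota^{*}A\cong(1+\tau)^{n-1}A$. Applying $\iota_{*}\rho_{*}$
 gives
 \begin{align*}
  (1+\tau)^{n-1}A\cong \iota_{*}\iota^{*}A\cong
  (1+\tau)^{n-1}\iota_{*}B.
 \end{align*}
 The category $D_{Z}(X')$ is Krull-Schmidt, and $\tau$ has no finite
 orbit on isomorphism classes of indecomposables. So $1+\tau$ is
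 injective on the free abelian group on these classes, and $A\cong
 \iota_{*}B$.

 Now $\iota^{*}A\cong(1+\tau)^{n-1}B$, and $\Hom^{*}(\iota^{*}A,B(-1))=
 \Hom^{*}(A,A(-1))=0$. So $B$ satisfies the hypothesis of Lemma
 \ref{lem:base}.
\end{proof}

\begin{cor}\label{cor:type}
 If $E$ is small and $w=w(E)$, then $E_{w}\cong V\otimes S_{k}$ for some
 $k$ and $V$.
\end{cor}
\begin{proof}
 By Proposition \ref{prop:equiv}, $\Hom^{*}_{X}(E,E)_{2w+1}=0$. By
 Corollary \ref{cor:top} and the symmetry,
 $\Hom^{*}(E_{w},E_{w}(-1))=0$.
\end{proof}

\begin{defin}
 We call $k$ the {\it type} of $E$. The {\it size} of $E$ is the pair
 $(w(E),\dim V)$. Sizes are ordered lexicographically.
\end{defin}

\subsection{Lowering sizes by twists}
In this subsection, $E$ is small of type $k$, and $w=w(E)>0$. We put
$S=S_{k}$ and
\begin{align*}
 V=\Hom^{*}(S,E_{w}),\qquad W=\Hom^{*}(S,E_{w-1}(-1)).
\end{align*}
By Lemma \ref{lem:lines} (b), $E_{w}\cong V\otimes S$ and
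$\Hom^{*}(S,E_{w}(-2))\cong V[2-d]$. Composition with $y_{1}$ and then
with $y_{0}$ gives maps
\begin{align}\label{eq:ab}
 V\stackrel{\alpha}{\longrightarrow}W
 \stackrel{\beta}{\longrightarrow}V[2-d].
\end{align}
We have $\beta\alpha=0$, because $y_{0}y_{1}=y_{1}y_{0}$ and
$E_{w+1}=0$. At the lowest weight, composition with $y_{1}$ and then
with $y_{0}$ gives
\begin{align}\label{eq:ba}
 \Hom^{*}(E_{-w},S)\to \Hom^{*}(E_{1-w},S(-1))\to
 \Hom^{*}(E_{-w},S(-2)).
\end{align}
By Serre duality on $X'$ and the symmetry, (\ref{eq:ba}) is dual to
(\ref{eq:ab}). Up to shifts and signs, we therefore write it as
$V^{\vee}\stackrel{\beta^{\vee}}{\longrightarrow}W^{\vee}
\stackrel{\alpha^{\vee}}{\longrightarrow}V^{\vee}$. Let $v=\dim V$, and
let $a$ and $b$ be the ranks of $\alpha$ and $\beta$.

\begin{lem}\label{lem:count}
 We have $\dim W=a+b$ and $ab=0$.
\end{lem}
\begin{proof}
 Up to shifts, the first sheet of the spectral sequence for
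 $\Hom^{*}_{X}(E,E)_{2w}$ is
 \begin{align*}
  V^{\vee}\otimes V\to (V^{\vee}\otimes W)\oplus (W^{\vee}\otimes V)\to
  V^{\vee}\otimes V.
 \end{align*}
 Up to signs, the first map has the components $1\otimes\alpha$ and
 $\beta^{\vee}\otimes 1$, and the second has the components $1\otimes
 \beta$ and $\alpha^{\vee}\otimes 1$. The kernel of the first is
 $\Ker\beta^{\vee}\otimes\Ker\alpha$, and the cokernel of the second is
 $\Coker\alpha^{\vee}\otimes\Coker\beta$. Both have dimension
 $(v-a)(v-b)$. So the middle cohomology has dimension
 \begin{align*}
  2v\dim W-2\bigl(v^{2}-(v-a)(v-b)\bigr)=2v(\dim W-a-b)+2ab.
 \end{align*}
 It survives in the spectral sequence, whose limit is zero by
 Proposition \ref{prop:equiv}. Since $v>0$ and $\dim W\geq a+b$, the
 claim follows.
\end{proof}

Let $H=\Hom^{*}_{X}(S,E)$ and $H'=\Hom^{*}_{X}(E,S)$. Up to a shift,
they are dual representations of $G$. By Corollary \ref{cor:top} and
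Lemma \ref{lem:lines} (c), their weights lie in $[-w,w]$. The functor
$\pi_{*}$ gives maps
\begin{align*}
 \epsilon:H_{w}\to \Hom^{*}(S,E_{w}),\qquad
 \epsilon':H'_{w}\to\Hom^{*}(E_{-w},S).
\end{align*}

\begin{lem}\label{lem:alternative}
 The spaces $H_{w}$ and $H'_{w}$ are nonzero, and $\epsilon$ or
 $\epsilon'$ is injective.
\end{lem}
\begin{proof}
 The first sheets of the spectral sequences for $H_{w}$ and $H'_{w}$ are
 (\ref{eq:ab}) and (\ref{eq:ba}). By Lemma \ref{lem:count}, both are
 exact in the middle. Let
 \begin{align*}
  \gamma:\Ker\alpha\to\Coker\beta,\qquad
  \gamma':\Ker\beta^{\vee}\to\Coker\alpha^{\vee}
 \end{align*}
 be the differentials on the second sheets. Then $\epsilon$ has image
 $\Ker\gamma$ and kernel $\Coker\gamma$, and likewise for $\epsilon'$.

 Suppose that $H_{w}=0$. Then $\gamma$ is invertible, so $a=b$, and both
 are zero by Lemma \ref{lem:count}. Thus $\gamma$ is an automorphism of
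 $V$ of degree $1-d\neq 0$. This is impossible, since $V$ is nonzero and
 of finite dimension. Hence $H_{w}\neq 0$, and $\dim H'_{w}=\dim
 H_{-w}=\dim H_{w}$.

 So the sum of the dimensions of the kernel and the cokernel is the same
 for $\gamma$ and $\gamma'$. The difference of these dimensions is $b-a$
 for $\gamma$, and $a-b$ for $\gamma'$. It follows that
 \begin{align}\label{eq:swap}
  \dim\Ker\gamma'=\dim\Coker\gamma,\qquad
  \dim\Ker\gamma=\dim\Coker\gamma'.
 \end{align}

 Suppose that $\epsilon(f)\neq 0$ and $\epsilon'(f')\neq 0$ for some $f$
 and $f'$. Since $E_{-w}$ and $E_{w}$ are sums of shifts of the
 exceptional object $S\in D(X')$, the composite
 $\epsilon(f)\circ\epsilon'(f')$ is nonzero. Then $f\circ f'$ is a
 nonzero element of $\Hom^{*}_{X}(E,E)_{2w}$, contrary to Proposition
 \ref{prop:equiv}. So $\Ker\gamma=0$ or $\Ker\gamma'=0$. By
 (\ref{eq:swap}), $\epsilon'$ or $\epsilon$ is injective.
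\end{proof}

\begin{prop}\label{prop:lower}
 If $E$ is small of type $k$ and $w(E)>0$, then $T_{k}(E)$ or
 $T_{k}^{-1}(E)$ has smaller size than $E$.
\end{prop}
\begin{proof}
 By the triangles for $T_{k}^{\pm 1}$, both objects have highest weight
 at most $w$. If $\epsilon$ is injective, then $(T_{k}E)_{w}\cong
 (V/H_{w})\otimes S$. If $\epsilon'$ is injective, then $E_{-w}\to
 (H'_{w})^{\vee}\otimes S$ is a split surjection with kernel
 $(T_{k}^{-1}E)_{-w}\cong (T_{k}^{-1}E)_{w}$. In either case, the part
 of weight $w$ has fewer than $v$ summands.
\end{proof}

\subsection{Classification}

\begin{lem}\label{lem:raise}
 Let $E$ be small of type $l$, let $w=w(E)$, and let $k\neq l$. Then (a)
 the largest weight of $\Hom^{*}_{X}(S_{k},E)$ is $w+1$; and (b) for
 $e\neq 0$, the object $T_{k}^{e}(E)$ has highest weight $w+1$ and type
 $k$.
\end{lem}
\begin{proof}
 Part (a) follows from Corollary \ref{cor:top} and Lemma \ref{lem:lines}
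 (c). Put $H=\Hom^{*}_{X}(S_{k},E)$. Since $T_{k}(S_{k})\cong
 S_{k}[1-d]$, for each $e\in\bZ$ we have an equivariant triangle
 \begin{align}\label{eq:powers}
  H[(1-d)e]\otimes S_{k}\to T_{k}^{e}(E)\to T_{k}^{e+1}(E).
 \end{align}
 So $T_{k}^{e}(E)$ has no weight above $w+1$. Its part of weight $w+1$
 has the form $V^{(e)}\otimes S_{k}$, with $V^{(0)}=0$ and triangles
 $H_{w+1}[(1-d)e]\to V^{(e)}\to V^{(e+1)}$. Let $i$ be the lowest degree
 of $H_{w+1}$. By induction on $|e|$, the lowest degree of $V^{(e)}$ is
 $i-1$ for $e>0$, and $i+(d-1)e$ for $e<0$. In particular, $V^{(e)}\neq
 0$ for $e\neq 0$.
\end{proof}

\begin{thm}\label{thm:spherical}
 (a) Every small object of $D(X)$, and in particular every spherical
 object, is a shift of $\Psi(S_{l})$ for some $l$ and some word $\Psi$
 in the functors $T_{k}^{\pm 1}$. (b) No nonempty reduced word fixes
 every $S_{l}$ up to a shift. So the $T_{k}$, $k\in\Pic Z$, freely
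 generate a free group.
\end{thm}
\begin{proof}
 By Proposition \ref{prop:lower}, some word takes a given small object
 to an object $E$ with $w(E)=0$. By Corollary \ref{cor:type},
 $\pi_{*}E\cong V\otimes S_{l}$. Since there is only one weight, $y_{0}$
 and $y_{1}$ act by zero on the cohomology sheaves of $E$. These sheaves
 are therefore sums of copies of $S_{l}$, and Lemma \ref{lem:simple} (b)
 gives (a).

 For (b), let $\Psi=T_{k_{r}}^{e_{r}}\cdots T_{k_{1}}^{e_{1}}$ with
 $r>0$, $e_{i}\neq 0$, and $k_{i}\neq k_{i+1}$. For $l\neq k_{1}$, Lemma
 \ref{lem:raise} (b) gives $w(\Psi(S_{l}))=r$.
\end{proof}

\begin{cor}\label{cor:canonical}
 On the total space of the canonical bundle of $\bP^{n}$, consider the
 sheaves $\Omega^{i}(i)$, $0\leq i\leq n$, on the zero section. Their
 twists generate a free group of rank $n+1$. Up to a shift, every
 spherical object is in the orbit of one of these sheaves.
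\end{cor}
\begin{proof}
 For $m=0$, we have $X=[\bA^{n+1}/\mu_{n+1}]$. The tilting bundles
 $\cO\oplus\cdots\oplus\cO(n)$ on the two spaces have the same
 endomorphism algebra. The resulting McKay equivalence takes the $S_{k}$
 to the objects $\Omega^{i}(i)[i]$, since both correspond to the simple
 modules at the vertices.
\end{proof}

In the same way, Theorem \ref{thm:spherical} classifies spherical
objects on the total space of $\oplus_{i}\cO(-c_{i})$ over $\bP^{n}$,
which is derived equivalent to $X$ by \cite{HL}.

\section{Cotangent bundle of $\bP^{n}$}\label{sec:cot}
Let $Z=\bP^{n}$, with homogeneous coordinates $x_{0},\ldots,x_{n}$, so
that $d=2n+1$. The function $\sum_{i} x_{i}y_{i}$ is a smooth map $X\to
\bA^{1}$, and its zero fiber is $T^{*}\bP^{n}$.

\subsection{$\bP^{n}$-objects}
Let $Y=T^{*}\bP^{n}$, and let $j:Y\to X$ be the inclusion. The sheaves
$S_{k}$ are $\bP^{n}$-objects on $Y$. Let $P_{k}$ be their twists. We
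use two facts from \cite{HT}. First, for $E\in D(Y)$ there is an exact
triangle
\begin{align}\label{eq:obstruction}
 E[1]\to j^{*}j_{*}E\to E\stackrel{\theta_{E}}{\longrightarrow}E[2].
\end{align}
Second, if $S$ is a $\bP^{n}$-object with $\theta_{S}\neq 0$, then
$j_{*}$ intertwines its twist with the spherical twist of $j_{*}S$
(\cite[Proposition 2.7]{HT}). Since $j_{*}S_{k}$ is spherical,
(\ref{eq:obstruction}) does not split for $S_{k}$. Hence
\begin{align}\label{eq:intertwine}
 j_{*}P_{k}^{\pm 1}(E)\cong T_{k}^{\pm 1}(j_{*}E)
 \qquad\mbox{for } E\in D_{Z}(Y).
\end{align}
The families in \cite{HT} are projective. This is no restriction for
objects supported on $Z$, because $X$ is open in the smooth projective
family $\{\sum_{i} x_{i}y_{i}=tz\}\subset
\bP(\cO(-1)^{\oplus(n+1)}\oplus\cO)\times\bA^{1}$. See also \cite{ADM}.

\begin{thm}\label{thm:P}
 Every $\bP^{n}$-object of $D(T^{*}\bP^{n})$ is a shift of $\Psi(S_{l})$
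 for some $l$ and some word $\Psi$ in the functors $P_{k}^{\pm 1}$. No
 nonempty reduced word in these functors fixes every $S_{l}$ up to a
 shift.
\end{thm}
\begin{proof}
 Let $E$ be a $\bP^{n}$-object. By (\ref{eq:obstruction}),
 \begin{align*}
  \dim\Hom^{i}(j_{*}E,j_{*}E)\leq
  \dim\Hom^{i}(E,E)+\dim\Hom^{i-1}(E,E)\leq 1,
 \end{align*}
 and the middle term is zero for $i<0$. So $j_{*}E$ is small, and hence
 supported on $Z$. By Theorem \ref{thm:spherical} (a) and
 (\ref{eq:intertwine}), $j_{*}\Psi^{-1}(E)$ is a shift of $S_{l}$ for
 some $\Psi$ and $l$. Since $j_{*}$ is exact and fully faithful on
 sheaves, $\Psi^{-1}(E)$ is a shift of $S_{l}$. The last claim follows
 from Theorem \ref{thm:spherical} (b) and (\ref{eq:intertwine}).
\end{proof}

\subsection{Pairs and triples}
We now treat two cases together. Either $Y=T^{*}\bP^{n}$, and a {\it
basic} object is a $\bP^{n}$-object; or $Y=X$, $j$ is the identity,
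$P_{k}=T_{k}$, and a basic object is a spherical object. For basic
objects $E$ and $F$, put
\begin{align*}
 [E,F]^{i}=\dim\Hom^{i}_{X}(j_{*}E,j_{*}F).
\end{align*}

\begin{lem}\label{lem:invariants}
 Let $\Phi\in\Aut D(Y)$. (a) $\Phi$ permutes the basic objects, and
 preserves $D_{Z}(Y)$ and the numbers $[E,F]^{i}$. (b) The class of a
 basic object in the Grothendieck group of $D_{Z}(Y)$ is $\pm[S_{k}]$
 for a unique $k$, which we call its {\it level}. The functor $\Phi$
 induces a permutation $\phi$ of the set $\bZ$ of levels.
\end{lem}
\begin{proof}
 Basic objects are defined by their graded endomorphism algebras. By
 Theorems \ref{thm:spherical} and \ref{thm:P}, they generate $D_{Z}(Y)$.
 For a $\bP^{n}$-object $E$, the object $j_{*}E$ is spherical by Theorem
 \ref{thm:P} and (\ref{eq:intertwine}). So $\theta_{E}$ spans
 $\Hom^{2}(E,E)$, and $j^{*}j_{*}E$ is the shifted cone of any nonzero
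 map $E\to E[2]$. Thus $[E,F]^{i}$ depends only on the category $D(Y)$.
 This proves (a).

 The Grothendieck groups of $D_{Z}(Y)$ and $D_{Z}(X)$ are both
 $K(\bP^{n})$. By Lemma \ref{lem:lines} (a) and the relation
 $(1-[\cO(-1)])^{n+1}=0$, the Euler form of $D_{Z}(X)$ vanishes. So the
 $T_{k}$, and hence the $P_{k}$, act trivially on this group. The
 classes $\pm[\cO(k)]$ are distinct, and (b) follows.
\end{proof}

\begin{lem}\label{lem:pair}
 Let $F$ be basic. If the sequence $[S_{k},F]^{\bullet}$ is a shift of
 $[S_{0},S_{1}]^{\bullet}$, then $F$ is a shift of $P_{k}^{e}(S_{k+1})$
 or $P_{k}^{e}(S_{k-1})$ for some $e$.
\end{lem}
\begin{proof}
 By (\ref{eq:intertwine}), we may take $Y=X$. By Lemma \ref{lem:lines}
 (a), the nonzero terms of the sequence are $n+1$ and $n+1$. Applying a
 power of $T_{k}$ to $F$ only shifts the sequence. So we may suppose
 that $F$ has the least size among the objects $T_{k}^{e}(F)$.

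 Suppose that $w(F)>0$. By Proposition \ref{prop:lower}, the type of $F$
 is not $k$. By Lemma \ref{lem:raise} (a), some $\Hom^{i}(S_{k},F)$ then
 has a weight greater than one. However, a representation of $G$ of
 dimension $n+1$ is trivial, standard, or dual to the standard one, so
 its weights are at most one.

 Hence $w(F)=0$. As in the proof of Theorem \ref{thm:spherical}, $F$ is
 a shift of some $S_{l}$. Lemma \ref{lem:lines} (a) and Serre duality
 show that the sequence has the terms $1,1$ if $l=k$, and a term greater
 than $n+1$ if $|l-k|\geq 2$.
\end{proof}

\begin{lem}\label{lem:triple}
 The first nonzero term of the sequence
 $[S_{k-1},P_{k}^{e}(S_{k+1})]^{\bullet}$ is $\binom{n+2}{2}$ for $e=0$,
 \ $\binom{n+1}{2}$ for $e>0$, and $(n+1)^{2}$ for $e<0$.
\end{lem}
\begin{proof}
 We may take $Y=X$ and $k=1$. Put $C_{e}=\RHom(S_{0},T_{1}^{e}(S_{2}))$
 and $Q=\Hom^{*}(S_{1},S_{2})\otimes\Hom^{*}(S_{0},S_{1})$. From
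 (\ref{eq:powers}), we get triangles
 \begin{align*}
  Q[-2ne]\to C_{e}\to C_{e+1}.
 \end{align*}
 Both $Q$ and $H^{*}(C_{0})$ start in degree zero. In that degree, $Q\to
 C_{0}$ is the multiplication $H^{0}(Z,\cO(1))^{\otimes 2}\to
 H^{0}(Z,\cO(2))$. This settles $e=0$, and shows that $H^{*}(C_{1})$
 starts in degree $-1$ with $\wedge^{2}H^{0}(Z,\cO(1))$. For $e\geq 1$,
 the map $C_{e}\to C_{e+1}$ is an isomorphism on cohomology of negative
 degree. For $e<0$, descending induction shows that $H^{*}(C_{e})$
 starts in degree $2ne$ with $Q^{0}$.
\end{proof}

\subsection{Autoequivalences}
Let $L$ be the tensor product with $\cO(1)$, so that $P_{k}\cong
L^{k}P_{0}L^{-k}$. Let $\Gamma\subset\Aut D(Y)$ be the subgroup
generated by $P_{0}$ and $L$.

\begin{lem}\label{lem:normalize}
 For $\Phi\in\Aut D(Y)$, we have $\phi(k)=\phi(0)+\delta(\Phi)k$, where
 $\delta:\Aut D(Y)\to\{\pm 1\}$ is a homomorphism. If $\delta(\Phi)=1$,
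 then the composite of $\Phi$ with some element of $\Gamma$ and some
 shift fixes every $S_{k}$.
\end{lem}
\begin{proof}
 Fix $k$. By Theorems \ref{thm:spherical} and \ref{thm:P}, a word in the
 twists takes $\Phi(S_{k})$ to a shift of $S_{\phi(k)}$, and it does not
 change levels. By Lemmas \ref{lem:invariants} and \ref{lem:pair},
 $\phi(k+1)=\phi(k)\pm 1$. Since $\phi$ is injective, the sign is
 independent of $k$.

 Let $\delta(\Phi)=1$. After composing with an element of $\Gamma$, we
 may suppose that $\phi$ is the identity and that $\Phi$ fixes $S_{0}$
 up to a shift. By Lemma \ref{lem:pair}, after composing with a power of
 $P_{0}$, it also fixes $S_{1}$ up to a shift.

 Suppose that $\Phi$ fixes $S_{k-1}$ and $S_{k}$ up to shifts. By Lemma
 \ref{lem:pair}, $\Phi(S_{k+1})$ is a shift of some
 $P_{k}^{e}(S_{k+1})$. The three numbers in Lemma \ref{lem:triple} are
 distinct, so $e=0$. We can pass from $S_{k}$ and $S_{k+1}$ to $S_{k-1}$
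 in the same way, since $[S_{k},S_{k-1}]^{\bullet}$ is a shift of
 $[S_{0},S_{1}]^{\bullet}$ by Serre duality, and
 $[P_{k}^{e}(S_{k-1}),S_{k+1}]^{\bullet}=
 [S_{k-1},P_{k}^{-e}(S_{k+1})]^{\bullet}$. So $\Phi(S_{k})\cong
 S_{k}[s_{k}]$ for all $k$. As $\Phi$ preserves
 $[S_{k},S_{k+1}]^{\bullet}$, the integers $s_{k}$ are equal.
\end{proof}

\begin{lem}\label{lem:standard}
 If $\Phi\in\Aut D(Y)$ fixes every $S_{k}$, then $\Phi\cong f_{*}$ for
 some $f\in\Aut(Y)$.
\end{lem}
\begin{proof}
 Let $x\in Y\setminus Z$. The object $\Phi^{-1}(\cO_{x})$ is not in
 $D_{Z}(Y)$, so by Lemma \ref{lem:simple} it is a shifted skyscraper
 sheaf. Hence, for each $c\in \bZ$, the derived fiber of
 $F=\Phi(\cO(c))$ at $x$ has dimension one.

 On $Z$, we have $\Hom^{*}_{Z}(F|_{Z},\cO(k))\cong H^{*}(Z,\cO(k-c))$
 for all $k$. The vanishing for $c-n\leq k\leq c-1$ makes $F|_{Z}$ a sum
 of shifts of $\cO(c)$, and the case $k=c$ gives $F|_{Z}\cong\cO(c)$. So
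 $F$ is a line bundle on $Y$. Since $\Pic Y=\Pic Z$, we have
 $\Phi(\cO(c))\cong\cO(c)$.

 Now let $x\in Y$ be any point. The object $\Phi(\cO_{x})$ has proper
 support, and $\Hom^{*}(\cO(c),\Phi(\cO_{x}))=\bC$ for all $c$. By Serre
 vanishing, it is a sheaf with Hilbert polynomial $1$, that is, a
 skyscraper sheaf. A Fourier-Mukai equivalence taking skyscraper sheaves
 to skyscraper sheaves is the composite of some $f_{*}$ and the tensor
 product with a line bundle (\cite[Corollary 5.23]{Hu}, whose proof
 applies to kernels with support proper over both factors). This line
 bundle is trivial, because $\Phi(\cO)\cong\cO$.
\end{proof}

\begin{thm}\label{thm:aut}
 Let $n\geq 2$, and let $Y$ be $T^{*}\bP^{n}$ or the total space of
 $\cO(-1)^{\oplus(n+1)}$ over $\bP^{n}$. Then $\Gamma$ is the free group
 on $P_{0}$ and $L$, and there is an exact sequence
 \begin{align*}
  1\to \Gamma\times\Aut(Y)\times\bZ\to \Aut D(Y)
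  \stackrel{\delta}{\longrightarrow}\{\pm 1\}\to 1,
 \end{align*}
 where $\bZ$ acts by shifts. The flop along $Z$ gives an element with
 $\delta=-1$.
\end{thm}
\begin{proof}
 An automorphism of $Y$ preserves $Z$, which is the union of the proper
 curves in $Y$. So it fixes $\cO(1)$ and each $S_{k}$, and commutes with
 $\Gamma$. By Lemmas \ref{lem:normalize} and \ref{lem:standard}, the
 product $\Gamma\times\Aut(Y)\times\bZ$ maps onto $\Ker\delta$.

 An element of the free group on $P_{0}$ and $L$ is uniquely of the form
 $\Psi L^{c}$, where $\Psi$ is a reduced word in the $P_{k}^{\pm 1}$.
 Suppose that $\Psi L^{c}f_{*}[s]$ is the identity functor. Its action
 on levels gives $c=0$. Then $\Psi$ is empty by Theorems
 \ref{thm:spherical} and \ref{thm:P}, and so $s=0$ and $f$ is the
 identity. This proves the freeness and the injectivity.

 Exchanging the coordinates $x_{i}$ and $y_{i}$ identifies the flop of
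 $Y$ with $Y$. It turns the flop into an involution of $Y\setminus Z$
 that does not extend to $Y$. By \cite{BO} for the standard flop, and
 \cite{Ka} and \cite{Na} for the Mukai flop, the structure sheaf of the
 fiber product over the contraction is the kernel of an equivalence. So
 some $\Phi\in\Aut D(Y)$ acts on the skyscraper sheaves of $Y\setminus
 Z$ by this involution. The group $\Gamma$ fixes these sheaves, so an
 element of $\Ker\delta$ acts on them, up to a shift, by an automorphism
 of $Y$. Hence $\delta(\Phi)=-1$.
\end{proof}

\begin{thebibliography}{ADM}

\bibitem[ADM]{ADM} N. Addington, W. Donovan, and C. Meachan, Mukai flops
and $\bP$-twists, J. Reine Angew. Math. 748 (2019).

\bibitem[AKO]{AKO} D. Auroux, L. Katzarkov, and D. Orlov, Mirror
symmetry for weighted projective planes and their noncommutative
deformations, Ann. of Math. 167 (2008).

\bibitem[BB]{BB} A. Bayer and T. Bridgeland, Derived automorphism groups
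of K3 surfaces of Picard rank 1, Duke Math. J. 166 (2017).

\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein, and P. Deligne, Faisceaux
pervers, Ast\'erisque 100 (1982).

\bibitem[BDL]{BDL} A. Bapat, A. Deopurkar, and A. Licata, Spherical
objects and stability conditions on 2-CY quiver categories, Math. Z. 303
(2023).

\bibitem[BM]{BM} A. Bayer and E. Macr\`i, The space of stability
conditions on the local projective plane, Duke Math. J. 160 (2011).

\bibitem[BO]{BO} A. Bondal and D. Orlov, Semiorthogonal decomposition
for algebraic varieties, alg-geom/9506012.

\bibitem[Bor]{Bo} A. Borel, Linear algebraic groups, second edition,
Springer, 1991.

\bibitem[El]{El} A. Elagin, Cohomological descent theory for a morphism
of stacks and for equivariant derived categories, Sb. Math. 202 (2011).

\bibitem[Ha]{Ha} W. Hara, Non-commutative crepant resolution of minimal
nilpotent orbit closures of type A and Mukai flops, Adv. Math. 318
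(2017).

\bibitem[HL]{HL} D. Halpern-Leistner, The derived category of a GIT
quotient, J. Amer. Math. Soc. 28 (2015).

\bibitem[HLS]{HLS} D. Halpern-Leistner and I. Shipman, Autoequivalences
of derived categories via geometric invariant theory, Adv. Math. 303
(2016).

\bibitem[HT]{HT} D. Huybrechts and R. Thomas, $\bP$-objects and
autoequivalences of derived categories, Math. Res. Lett. 13 (2006).

\bibitem[Hu]{Hu} D. Huybrechts, Fourier-Mukai transforms in algebraic
geometry, Oxford University Press, 2006.

\bibitem[HW]{HW} W. Hara and M. Wemyss, Spherical and semibrick
classifications, arXiv:2205.11552.

\bibitem[IU]{IU} A. Ishii and H. Uehara, Autoequivalences of derived
categories on the minimal resolutions of $A_{n}$-singularities on
surfaces, J. Differential Geom. 71 (2005).

\bibitem[IUU]{IUU} A. Ishii, K. Ueda, and H. Uehara, Stability
conditions on $A_{n}$-singularities, J. Differential Geom. 84 (2010).

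\bibitem[Ka]{Ka} Y. Kawamata, $D$-equivalence and $K$-equivalence,
J. Differential Geom. 61 (2002).

\bibitem[KS]{KS} A. Keating and I. Smith, Symplectomorphisms and
spherical objects in the conifold smoothing, Compos. Math. 160 (2024).

\bibitem[Na]{Na} Y. Namikawa, Mukai flops and derived categories,
J. Reine Angew. Math. 560 (2003).

\bibitem[Ok]{Ok} S. Okada, On stability manifolds of Calabi-Yau
surfaces, Int. Math. Res. Not. (2006).

\bibitem[Po]{Po} A. Polishchuk, $K$-theoretic exceptional collections at
roots of unity, J. K-Theory 7 (2011).

\bibitem[Se]{Se} P. Seidel, Lagrangian homology spheres in $(A_{m})$
Milnor fibres via $\bC^{*}$-equivariant $A_{\infty}$-modules,
Geom. Topol. 16 (2012).

\bibitem[Sh]{Sh} P. Shimpi, Torsion pairs and 3-fold flops, preprint,
2025.

\bibitem[ST]{ST} P. Seidel and R. Thomas, Braid group actions on derived
categories of coherent sheaves, Duke Math. J. 108 (2001).

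\end{thebibliography}

\end{document}
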